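\documentclass[12pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Eigenvalues, Perfect Matchings, and Hamilton Cycles\\ in Sparse Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Fix $k \ge 3$, and let $H$ be an $n$-vertex $k$-uniform hypergraph whose minimum degree is
  comparable to its average degree.  We prove that if the Friedman-Wigderson eigenvalues of $H$
  satisfy $\lambda_2 \le c\lambda_1/\log n$, then $H$ has a perfect matching when $k \mid n$ and a
  loose Hamilton cycle when $(k-1) \mid n$.  Earlier theorems of Lenz-Mubayi and H\`an-Han-Morris
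  require $\lambda_2/\lambda_1$ to be at most a power of the density, and apply only to hypergraphs
  with more than $n^{k-1}$ edges.  Our main result uses a weaker spectral parameter and applies to
  hypergraphs with $O(n \log n)$ edges.  It is a deterministic criterion which implies the
  Johansson-Kahn-Vu threshold for perfect matchings in random hypergraphs, as well as the threshold
  for loose Hamilton cycles.  The proof uses no absorbers.
\end{abstract}

\section{Introduction}

Since the work of Thomason~\cite{Th} and of Chung, Graham, and Wilson~\cite{CGW}, the second
eigenvalue has been the standard certificate that a graph behaves like a random one.  It is most
useful for sparse graphs.  A regular graph of even order with a modest spectral gap has a perfect
matching.  Krivelevich and Sudakov~\cite{KS} proved that a ratio of about $\log n$ between the two
largest eigenvalues forces a Hamilton cycle, and Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy,
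and Sudakov~\cite{DMMPS} reduced this ratio to a constant.  None of these conditions involves the
density of the graph.  The purpose of this paper is to prove a theorem of the same kind for
hypergraphs.

\subsection{Previous Results}

A \emph{$k$-graph} is a $k$-uniform hypergraph.  For an $n$-vertex $k$-graph $H$ with at least one
edge, we write
\[
  p = \frac{k!\,|E(H)|}{n^k} \qquad\text{and}\qquad D = \frac{k\,|E(H)|}{n}
\]
for its density and average degree.  The minimum degree is $\delta(H)$, and $\Delta_2(H)$ is the
largest number of edges containing a pair of vertices.  A \emph{perfect matching} is a partition of
$V(H)$ into edges.  A \emph{loose Hamilton cycle} is a cyclic sequence of edges covering $V(H)$ in
which consecutive edges share exactly one vertex and all other pairs of edges are disjoint.  These
can exist only if $k \mid n$ and $(k-1) \mid n$, respectively.

Friedman and Wigderson~\cite{FW} introduced eigenvalues $\lambda_1(H)$ and $\lambda_2(H)$ for
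coregular hypergraphs.  Lenz and Mubayi~\cite{LM} extended the definition to all hypergraphs and
showed that, for dense coregular hypergraphs, a large spectral gap is equivalent to linear
quasirandomness.  Dense quasirandom $k$-graphs of large minimum degree contain perfect
matchings~\cite{LM2} and loose Hamilton cycles~\cite{LMM}.  For sparse $3$-graphs, Lenz and
Mubayi~\cite{LM2} found a perfect matching under a codegree condition and the assumption $\lambda_2
\le cp^{16}n^{3/2}$.  The best bounds known to us are the following consequences of the work of
H\`an, Han, and Morris.

\begin{thm} \label{thm:HHM} \textbf{(H\`an-Han-Morris~\cite{HHM})}
  For $k \ge 3$ and $\alpha > 0$ there is $c > 0$ such that the following holds for large $n$.  Let
  $H$ be an $n$-vertex $k$-graph with $\delta(H) \ge \alpha D$.
  \begin{itemize}
    \item If $k \mid n$ and $\lambda_2(H) \le c\,p^{k/2} \cdot pn^{k/2}$, then $H$ has a perfect
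      matching.
    \item If $(k-1) \mid n$ and $\lambda_2(H) \le c\,p^{(k-1)/2} \cdot pn^{k/2}$, then $H$ has a
      loose Hamilton cycle.
  \end{itemize}
\end{thm}

Here $pn^{k/2}$ is essentially $\lambda_1(H)$, so the required gap is polynomial in $1/p$.  Since
$\lambda_2(H) \ge 1-p$, Theorem~\ref{thm:HHM} says nothing about hypergraphs with $O(n^{k-1})$ edges.

Random hypergraphs need far fewer edges.  Johansson, Kahn, and Vu~\cite{JKV} solved Shamir's problem
by proving that average degree $C\log n$ suffices for a perfect matching, and the same order suffices
for a loose Hamilton cycle~\cite{DFLS}.  These proofs, and the later one in~\cite{FKNP}, rely on the
randomness of the host.  The pseudorandom results above rely instead on small absorbers, which do not
exist at such densities.  Indeed, a first moment calculation shows that if two edge-disjoint nonempty
matchings in a random $k$-graph of polylogarithmic average degree cover the same vertices, then they
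cover at least $n/(\log n)^{O(1)}$ vertices.

\subsection{Our Results}

The gap between $\lambda_1$ and $\lambda_2$ opens only at about $n^{k/2}$ edges, even in random
hypergraphs (see~\cite{LP}).  To reach lower densities we use a parameter $\mu(H)$, defined in
Section~\ref{sec:eig}.  It measures the same multilinear map as $\lambda_2(H)$, but only two of the
$k$ arguments are measured in the Euclidean norm.  It always satisfies $\mu(H) \le
\lambda_2(H)/(pn^{k/2})$.

\begin{thm} \label{thm:main} \textbf{(Main Result)}
  For every $k \ge 3$ and $\alpha > 0$ there is $c > 0$ with the following property.  Let $H$ be an
  $n$-vertex $k$-graph of average degree $D > 0$ such that
  \[
    \delta(H) \ge \alpha D, \qquad \mu(H) \le \frac{c}{\sqrt{\log n}}, \qquad
    \Delta_2(H) \le \frac{cD}{\log n}.
  \]
  \begin{itemize}
    \item If $k \mid n$, then $H$ has a perfect matching.
    \item If $(k-1) \mid n$, then $H$ has a loose Hamilton cycle.
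  \end{itemize}
\end{thm}

In terms of the usual eigenvalues, we obtain a criterion with no density or codegree hypothesis.

\begin{cor} \label{cor:eig}
  For every $k \ge 3$ and $\alpha > 0$ there is $c > 0$ such that both conclusions of
  Theorem~\ref{thm:main} hold whenever $\delta(H) \ge \alpha D > 0$ and $\lambda_2(H) \le
  c\lambda_1(H)/\log n$.
\end{cor}

Theorem~\ref{thm:main} also reaches the threshold for random hypergraphs, so it gives a new proof of
the following known result.

\begin{cor}[\cite{JKV,DFLS}] \label{cor:random}
  For every $k \ge 3$ there is $C$ such that, with high probability, the binomial random $k$-graph of
  expected degree at least $C \log n$ satisfies both conclusions of Theorem~\ref{thm:main}.
\end{cor}

\begin{remarks} \hspace{1cm}
\begin{itemize}
  \item Some gap is necessary.  If $A$ is a set of odd size close to $n/2$, then the $k$-sets meeting
    $A$ in an even number of vertices form an almost regular $k$-graph with no perfect matching.  Two
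    disjoint cliques of almost equal size have no Hamilton cycle.  In both examples $\mu = O(1)$ and
    $\lambda_2 = O(\lambda_1)$, so the spectral conditions above are best possible up to their
    logarithmic factors.

  \item We are not able to remove these factors.  We conjecture that $\delta(H) \ge \alpha D$ and
    $\mu(H) \le c$ suffice, even for bounded $D$.  Up to the value of $c$, Corollary~\ref{cor:eig}
    contains Theorem~\ref{thm:HHM} for all $p \le 1/\log n$, but it does not do so for constant $p$.

  \item If every $(k-1)$-set lies in the same number of edges, then $\Delta_2(H)/D = (k-1)/(n-1)$.
    For such hypergraphs and large $n$, the condition $\lambda_2 \le c\lambda_1/\sqrt{\log n}$ is
    enough.
\end{itemize}
\end{remarks}

Here is the idea for matchings.  Let $f(S)$ be the number of vertices missed by a largest matching
inside $S$.  Adding an \emph{edge} to $S$ never increases $f$.  We show that, because of the spectral
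gap, adding a \emph{random $k$-set} to a random $S$ is almost as good: the probability that $f \ge t$
falls at a rate proportional to the influence of this event.  A missed vertex, on the other hand,
creates influence, since every edge through it offers an improvement.  With $t$ missed vertices the
influence is at least of order $t/\mu^2$, so $f$ decays exponentially at rate $1/\mu^2$ as $S$ grows.
By the time $S$ contains half of the vertices, it usually has a perfect matching.  The same is true of
its complement, and the two matchings together cover $H$.  For cycles we run this argument on paths
with one moving end.

The link between growth and influence is modeled on the Margulis-Russo formula~\cite{Ru} and its use
for sharp thresholds~\cite{Fr}, and the edges through a missed vertex play the role of P\'osa's
boosters~\cite{Po}.  The main new point is that the link survives when the property is monotone only
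along the edges of a fixed sparse hypergraph.

Section~\ref{sec:eig} defines the eigenvalues and deduces Corollary~\ref{cor:eig}.
Section~\ref{sec:frac} finds a well-behaved fractional perfect matching, and Section~\ref{sec:mix}
proves a mixing lemma for functions of a random vertex set.  The two influence inequalities are in
Section~\ref{sec:influence}.  Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:random} treats random hypergraphs.  We write $S+v$ and $S-v$ for $S \cup \{v\}$ and
$S \setminus \{v\}$, $\one_X$ for the indicator vector of $X$, and $x_+ = \max(x,0)$, $x_- =
\max(-x,0)$.

\section{Hypergraph Eigenvalues} \label{sec:eig}

Let $V = V(H)$.  For a $k$-linear map $\phi : (\mathbb{R}^V)^k \to \mathbb{R}$, we abbreviate its
value on the standard basis vectors of $v_1,\dots,v_k$ to $\phi(v_1,\dots,v_k)$.

\begin{definition} \textbf{(\cite{FW,LM})}
  The \emph{adjacency map} $\tau$ of $H$ has $\tau(v_1,\dots,v_k) = 1$ if $\{v_1,\dots,v_k\}$ is an
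  edge and $0$ otherwise.  The map $J$ takes the value $1$ on all tuples of basis vectors.  With
  $\|\phi\|$ denoting the maximum of $|\phi(x_1,\dots,x_k)|$ over Euclidean unit vectors, put
  $\lambda_1(H) = \|\tau\|$ and $\lambda_2(H) = \|\tau - pJ\|$.
\end{definition}

These are the eigenvalues with respect to the partition $1 + \dots + 1$ in~\cite{LM}.

\begin{definition}
  For a symmetric $k$-linear map $\phi$, let
  \[
    \|\phi\|_* = \max\bigl\{ |\phi(x_1,\dots,x_k)| : \|x_1\|_2, \|x_2\|_2 \le 1 \text{ and }
    \|x_i\|_\infty \le 1 \text{ for } i \ge 3 \bigr\},
  \]
  and let $\mu(H) = \|\tau - pJ\|_* / (pn^{k-1})$.
\end{definition}

For $k=3$, a mixed norm of this kind was used by Blanc and Doron~\cite{BD}.

A \emph{weighting} $w$ assigns a nonnegative number $w_e$ to each $k$-subset $e$ of $V$.  Define
$\phi_w(v_1,\dots,v_k) = w_{\{v_1,\dots,v_k\}}/(k-1)!$ if the $v_i$ are distinct and $0$ otherwise.
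Put
\[
  d_w(v) = \sum_{e \ni v} w_e, \qquad A_w(u,v) = \frac{1}{k-1}\sum_{e \supseteq \{u,v\}} w_e
  \quad (u \ne v), \qquad A_w(v,v) = 0.
\]
The matrix $A_w$ represents $\phi_w(\cdot,\cdot,\one_V,\dots,\one_V)$ and has row sums $d_w(v)$.
Hence $\|\phi_w\|_*$ is monotone in $w$, and
\begin{equation} \label{eq:schur}
  \|\phi_w\|_* \le \max_v d_w(v).
\end{equation}

Let $\sigma$ be the weighting which is $1/D$ on the edges of $H$ and $0$ elsewhere, and let $\phi_0 =
J/n^{k-1}$.  Since $pn^{k-1} = (k-1)!\,D$, we have $\mu(H) = \|\phi_\sigma - \phi_0\|_*$.  If $\mu(H)
\le \eps$, then substituting suitable vectors gives
\begin{gather}
  \Bigl|\phi_\sigma(\one_{X_1},\dots,\one_{X_k}) - n^{1-k}\prod_i |X_i|\Bigr|
    \le \eps\sqrt{|X_1||X_2|}, \label{eq:mix} \\
  \sum_v (d_\sigma(v) - 1)^2 \le \eps^2 n. \label{eq:deg}
\end{gather}
Let $\sigma_X$ be the restriction of $\sigma$ to the edges meeting $X$.  For nonnegative vectors,
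$\phi_{\sigma_X}(x_1,\dots,x_k)$ is at most the sum of the $k$ values of $\phi_\sigma$ obtained by
restricting one $x_i$ to $X$.  Comparing each of these with $\phi_0$ yields
\begin{equation} \label{eq:small}
  \|\phi_{\sigma_X}\|_* \le k\bigl(\eps + \sqrt{|X|/n}\bigr).
\end{equation}

\begin{proof}[Proof that Theorem~\ref{thm:main} implies Corollary~\ref{cor:eig}]
We have $\|\phi\|_* \le n^{(k-2)/2}\|\phi\|$, so $\mu(H) \le \lambda_2/(pn^{k/2})$.  Also $\lambda_1
\le \lambda_2 + pn^{k/2}$.  For $c \le 1/2$ the hypothesis therefore gives $\mu(H) \le 2c/\log n$.
Every entry of $A_\sigma$ is within $\mu(H)$ of $1/n$.  The diagonal entries show that $\mu(H) \ge
1/n$, and the others then show that $\Delta_2(H) \le 2k\mu(H)D$.
\end{proof}

\section{Fractional Perfect Matchings} \label{sec:frac}

In this section we reweight $H$ to make it regular.  If $H$ is already regular, one can take $w =
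\sigma$ and skip to Section~\ref{sec:mix}.

\begin{prop} \label{prop:frac}
  For $\alpha, \eta \in (0,1]$ there are $\eps > 0$ and $K \ge 1$, depending only on $k$, $\alpha$,
  and $\eta$, such that the following holds.  If $\delta(H) \ge \alpha D$ and $\mu(H) \le \eps$, then
  there is a weighting $w \le K\sigma$ with $d_w(v) = 1$ for all $v$ and $\|\phi_w - \phi_0\|_* \le
  \eta$.
\end{prop}

\begin{proof}
Put $\xi = \eta/7$, $M = 4k^2/(\alpha\xi)$, and $K_0 = \max\{20k/\alpha, 4(4M)^k\}$.  We take $\eps$
small in terms of these.

\medskip\noindent\emph{Claim:} For every $b \in [\xi,1]^V$ there is a weighting $w' \le K_0\sigma$
with $d_{w'} = b$.

\medskip
The attainable degree vectors form a compact convex set.  If $b$ is not in it, then some $y \in
\mathbb{R}^V$ satisfies
\[
  K_0 \sum_e \sigma_e\, y(e)_+ < \sum_v b_v y_v, \qquad\text{where } y(e) = \sum_{v \in e} y_v.
\]
The right side is positive, so we may scale $y$ to have $\sum_v (y_v)_+ = n$, and then $\sum_v
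(y_v)_- \le n/\xi$.  For a contradiction it suffices to show that $Q := \sum_e \sigma_e\, y(e)_+ \ge
n/K_0$.

Let $U_s = \{v : y_v > s\}$ and $N_s = \{v : y_v < -s/(2k)\}$.  Then $\int_0^\infty |U_s|\,ds = n$
and $\int_0^\infty |N_s|\,ds \le 2kn/\xi$.  For $s \ge M$ we have $|N_s| \le \alpha n/(2k)$.  An edge
which meets $U_s$ and avoids $N_s$ has $y(e) > s/2$.  By~\eqref{eq:mix}, for $s \ge M$ such edges have
total $\sigma$-weight at least
\[
  \frac1k\Bigl(\alpha|U_s| - (k-1)\one_{U_s}^T A_\sigma \one_{N_s}\Bigr)
  \ge \frac{\alpha}{2k}|U_s| - \eps\bigl(|U_s| + |N_s|\bigr).
\]
If $\int_M^\infty |U_s|\,ds \ge n/4$, then integrating this bound gives $Q \ge \alpha n/(20k)$.
Otherwise $\int_{1/2}^M |U_s|\,ds \ge n/4$, so $|U_{1/2}| \ge n/(4M)$.  By~\eqref{eq:mix}, the edges
inside $U_{1/2}$ have weight at least $((4M)^{-k} - \eps)n/k$.  Each has $y(e) \ge k/2$, so $Q \ge
(4M)^{-k}n/4$.  This proves the claim.

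\medskip
In the rest of the proof, $o(1)$ tends to zero with $\eps$, uniformly in $H$.  By~\eqref{eq:deg}, the
set $X = \{v : d_\sigma(v) > 1+\xi\}$ has size $o(n)$.  So $\|\phi_{\sigma_X}\|_* = o(1)$
by~\eqref{eq:small}, and in particular $\sum_v d_{\sigma_X}(v)^2 = o(n)$.  Let
\[
  w^0 = (1-2\xi)(\sigma - \sigma_X), \qquad b = 1 - d_{w^0}.
\]
Then $b \in [\xi,1]^V$.  Moreover $b \le 2\xi + |1 - d_\sigma| + d_{\sigma_X}$, so $X' = \{v : b_v >
3\xi\}$ has size $o(n)$.

Take $w'$ from the claim and put $w = w^0 + w'$, so that $d_w = 1$ and $w \le (K_0+1)\sigma$.  The
part of $w'$ on edges meeting $X'$ has norm $o(1)$ by~\eqref{eq:small}, and the remaining part has
norm at most $3\xi$ by~\eqref{eq:schur}.  Since $\|\phi_\sigma\|_* \le 1+\eps$, we conclude that
$\|\phi_w - \phi_0\|_* \le 5\xi + o(1) \le \eta$.
\end{proof}

\section{Mixing on Random Subsets} \label{sec:mix}

From here to the end of Section~\ref{sec:proof}, $H$ satisfies the hypotheses of
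Theorem~\ref{thm:main}, with $\alpha \le 1$ and $\eps = c/\sqrt{\log n}$.  The letter $C$ and all
implied constants depend only on $k$ and $\alpha$, and $c$ is chosen last.  Since $\Delta_2(H) \ge
D/n$, making $c$ small forces $n$ to be large.  Put $\rho = 10^{-4}k^{-2}$.

We treat the two conclusions together.  In the \emph{matching case} let $W = V$.  In the \emph{cycle
case} fix a vertex $a$ and let $W = V - a$.

Let $\rho n \le j \le 3n/4$.  Choose a uniformly random $j$-set $S \subseteq W$, and then choose
distinct vertices $v_1,\dots,v_k$ uniformly from $W \setminus S$.  For a weighting $\nu$, define the
random variable
\[
  \omega_\nu = n^{k-1}\phi_\nu(v_1,\dots,v_k).
\]
For $I \subseteq \{1,\dots,k\}$ write $v_I = \{v_l : l \in I\}$.

\begin{definition}
  A real random variable has \emph{type $i$} if it equals $h(S \cup v_I, v_i)$ for some function $h$
  and some fixed $I \subseteq \{1,\dots,k\} \setminus \{i\}$.
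\end{definition}

Such a variable may depend on the other vertices $v_l$, but only through the set $S \cup v_I$.  The
next lemma says that this dependence does not harm the mixing property of $H$.

\begin{lemma} \label{lem:mix}
  There is $C_0 = C_0(k)$ such that if $Y$ has type $i$, $Y'$ has type $i'$, and $i \ne i'$, then
  \[
    \bigl|\E[(\omega_\nu - 1)YY']\bigr| \le C_0\,\|\phi_\nu - \phi_0\|_*\,
    (\E Y^2)^{1/2}(\E Y'^2)^{1/2}.
  \]
\end{lemma}

\begin{proof}
Let $q = \phi_\nu - \phi_0$, $Y = h(S \cup v_I, v_i)$, and $Y' = h'(S \cup v_{I'}, v_{i'})$.  Let
$\mathcal{H}$ be the space of complex functions on the subsets of $W$, with the standard inner
product.  Define $h_v \in \mathcal{H}$ by $h_v(U) = h(U,v)$ if $|U| = j+|I|$ and $v \notin U$, and
$h_v(U) = 0$ otherwise.  Define $h'_v$ in the same way.

View $\mathcal{H}$ as a tensor product of copies of $\mathbb{C}^2$, one for each vertex.  Let $B^l_v$
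act on the copy at $v$ as the matrix unit with its $1$ in position $(\one_I(l),\one_{I'}(l))$.  These
operators have norm $1$, and operators at different vertices commute.  For distinct $v_1,\dots,v_k$,
\[
  \sum_{S} h(S \cup v_I, v_i)\,h'(S \cup v_{I'}, v_{i'})
  = \Bigl\langle h_{v_i}, \prod_{l=1}^k B^l_{v_l}\, h'_{v_{i'}} \Bigr\rangle,
\]
where $S$ ranges over the $j$-subsets of $W$ avoiding $v_1,\dots,v_k$.  Multiply by
$q(v_1,\dots,v_k)$, sum over all tuples of distinct vertices of $W$, and call the result $\Sigma$.

Partition $W$ into $W_1,\dots,W_k$ by placing the vertices independently and uniformly at random.
Then $\Sigma$ is $k^k$ times the expectation of the same sum restricted to $W_1 \times \dots \times
W_k$.  For a fixed partition, the restricted sum is
\[
  \sum_{u \in W_i}\ \sum_{v \in W_{i'}}
  \bigl\langle (B^i_u)^* h_u,\ M_{uv}\, B^{i'}_v h'_v \bigr\rangle,
  \qquad
  M_{uv} = \sum_{\substack{v_l \in W_l \\ v_i = u,\ v_{i'} = v}} q(v_1,\dots,v_k)
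  \prod_{l \ne i,i'} B^l_{v_l}.
\]

We bound the norm of the block matrix $M = (M_{uv})$.  For each $l \ne i,i'$, split $B^l_v$ into its
Hermitian and skew-Hermitian parts.  This writes $M$ as a sum of $2^{k-2}$ terms.  Up to a scalar of
modulus one, each term has the same form as $M$ with Hermitian operators $F^l_v$ of norm at most $1$
in place of $B^l_v$.  The sets $W_l$ are disjoint, so all the $F^l_v$ with $v \in W_l$ commute, and
they have a common orthonormal eigenbasis.  In this basis the term is a direct sum of real matrices.
Each is a submatrix of the matrix obtained from $q$ by inserting, in every position $l \ne i,i'$, a
vector of eigenvalues which is supported on $W_l$ and has entries in $[-1,1]$.  Such a matrix has norm
at most $\|q\|_*$.  Therefore $\|M\| \le 2^{k-2}\|q\|_*$, and
\[
  |\Sigma| \le (2k)^k\|q\|_* \Bigl(\sum_v \|h_v\|^2\Bigr)^{1/2}\Bigl(\sum_v \|h'_v\|^2\Bigr)^{1/2}.
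\]

It remains to normalize.  Let $N = \binom{|W|}{j}$.  There are $\Theta_k(n^kN)$ outcomes
$(S,v_1,\dots,v_k)$, and $\omega_\nu - 1 = n^{k-1}q(v_1,\dots,v_k)$, so the expectation in the lemma
is $O_k(|\Sigma|/(nN))$.  The pair $(S \cup v_I, v_i)$ is uniform on a set of size $O_k(nN)$, because
$j \ge \rho n$.  So $\sum_v\|h_v\|^2 = O_k(nN\,\E Y^2)$, and likewise for $h'$.
\end{proof}

Now fix $\eta = 1/(6k + 2k^2C_0)$, and let $w$ and $K$ be given by Proposition~\ref{prop:frac}.  We
will use both weightings: $w$ is regular, while $\sigma$ has the much smaller error $\eps$.

For $v \in V$ and $U \subseteq W - v$, let $\bar\omega_{\nu,i}(U,v)$ be the average of
$n^{k-1}\phi_\nu(v_1,\dots,v_k)$ over all tuples of distinct vertices with
\[
  v_1,\dots,v_{i-1} \in U, \qquad v_i = v, \qquad v_{i+1},\dots,v_k \in W \setminus U.
\]

\begin{lemma} \label{lem:deg}
  Let $\nu \in \{\sigma,w\}$, $v \in V$, and $1 \le i \le k$.  Let $U$ be a uniformly random subset of
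  $W - v$ of a given size between $\rho n/3$ and $4n/5$.  Then $\bar\omega_{\nu,i}(U,v) =
  O(d_\nu(v))$ always, and with probability at least $1 - n^{-10}$,
  \[
    |\bar\omega_{\nu,i}(U,v) - d_\nu(v)| \le \eta\, d_\nu(v).
  \]
\end{lemma}

\begin{proof}
Let $x = |U|/|W-v|$ and $\theta = x^{i-1}(1-x)^{k-i}$, so $\theta = \Omega(1)$.  The number of tuples
being averaged is $(1+O(1/n))\theta n^{k-1}$.  Let $\Sigma(U)$ be the sum of $\phi_\nu$ over them.
The first assertion follows from $\Sigma(U) \le d_\nu(v)$.

Put $\kappa = K\Delta_2(H)/D \le Kc/\log n$.  Suppose first that $U$ contains each vertex
independently with probability $x$.  Then $\E\Sigma(U) = \theta(d_\nu(v) - O(\kappa))$.  Changing the
status of a vertex $u$ changes $\Sigma(U)$ by at most $(k-1)A_\nu(v,u) \le \kappa$, and these bounds
sum to at most $k\,d_\nu(v)$.  Recall that $d_\nu(v) \ge \alpha$.  By the bounded differences
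inequality~\cite{Mc}, the probability that $\Sigma(U)$ deviates from its mean by more than
$\eta\theta d_\nu(v)/2$ is at most $2\exp(-\Omega(d_\nu(v)/\kappa)) \le n^{-12}$.  The given size of
$U$ is the most likely one, so conditioning on it costs a factor of at most $n+1$.
\end{proof}

\section{Deficiency and Influence} \label{sec:influence}

This section defines the function that we track and proves two inequalities about it.  A \emph{loose
path} is a sequence of edges in which consecutive edges share exactly one vertex and all other pairs
are disjoint.  It \emph{joins} distinct vertices $a$ and $v$ if $a$ lies only in its first edge and
$v$ only in its last.

\begin{definition}
  A \emph{state} is a pair $(S,v)$ with $S \subseteq W$ and $v \in W \setminus S$.  Its \emph{level}
  is $|S|$.  Its \emph{deficiency} $f(S,v)$ and the \emph{step} $r$ are as follows.
  \begin{itemize}
    \item In the matching case, $f(S,v)$ is the least number of vertices of $S$ missed by a matching
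      in $H[S]$; it does not depend on $v$.  We put $r = k$ and call a level $j$ \emph{proper} if $r
      \mid j$.
    \item In the cycle case, $f(S,v)$ is the least number of vertices of $S$ missed by a loose path
      in $H[S+a+v]$ joining $a$ and $v$, or $\infty$ if there is no such path.  We put $r = k-1$ and
      call $j$ \emph{proper} if $r \mid j+1$.
  \end{itemize}
  Distinct vertices $v_1,\dots,v_{r+1} \in W \setminus S$ define a \emph{move} from $(S,v_1)$ to
  $(S + v_1 + \dots + v_r,\ v_{r+1})$.  The move is \emph{legal} if $\{v_1,\dots,v_k\} \in E(H)$.
\end{definition}

In both cases the following properties are immediate.
\begin{itemize}
  \item[(F1)] A legal move does not increase $f$.
  \item[(F2)] If $f(S,v) = 0$, then $|S|$ is proper.
  \item[(F3)] If $f(S,v) = t < \infty$, then $f(S-u,v) < t$ for at least $t$ vertices $u \in S$.
\end{itemize}

Fix an integer $t \ge 1$ and let $g$ be the indicator of $f \ge t$.  Let $P_j^t$ be the mean of $g$
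over the states of level $j$.  Consider a uniformly random move from level $j$, legal or not, and put
\[
  G = g(S + v_1 + \dots + v_r,\ v_{r+1}), \qquad Z = G - g(S,v_1), \qquad I_j^t = \PP(Z \ne 0).
\]
We call $I_j^t$ the \emph{influence}.  Note that $\E Z = P^t_{j+r} - P^t_j$ and $\E|Z| = \E Z^2 =
I_j^t$.

In both cases $Z$ is determined by $S,v_1,\dots,v_k$.  Exposing these vertices one at a time gives $Z
= z_1 + \dots + z_k$, where
\[
  z_1 = \E[Z \mid S,v_1], \qquad
  z_i = \E[G \mid S,v_1,\dots,v_i] - \E[G \mid S,v_1,\dots,v_{i-1}] \quad (i \ge 2).
\]
For $l \le k-1$, the variable $G$ depends on $S,v_1,\dots,v_l$ only through their union, so
\[
  \E[G \mid S,v_1,\dots,v_l] = m(S + v_1 + \dots + v_l)
\]
for a function $m$ of sets.  It follows that $z_i$ is a function of the pair $(S + v_1 + \dots +
v_{i-1},\ v_i)$.  In particular $z_i$ has type $i$.  The $z_i$ are orthogonal, and
\begin{equation} \label{eq:z}
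  |z_i| \le 2, \qquad \E|z_i| \le 2I_j^t, \qquad \sum_i \E z_i^2 = I_j^t.
\end{equation}

\subsection{Influence forces growth}

\begin{prop} \label{prop:growth}
  If $\rho n \le j \le 3n/4$, then $P_j^t - P_{j+r}^t \ge \frac12 I_j^t - n^{-8}$.
\end{prop}

\begin{proof}
If $\omega_w \ne 0$, then the move is legal, so $Z \in \{0,-1\}$ by (F1).  Hence $\omega_w(Z + Z^2) =
0$ always, and
\[
  \E[Z + Z^2] = -\sum_i \E\bigl[(\omega_w - 1)(z_i + z_i^2)\bigr]
  - \sum_{i \ne i'} \E\bigl[(\omega_w - 1)z_iz_{i'}\bigr].
\]
By Lemma~\ref{lem:mix}, the second sum is at most $k^2C_0\eta I_j^t$ in absolute value.

In the $i$th term of the first sum, condition on the set $U = S + v_1 + \dots + v_{i-1}$ and on
$v_i$.  This determines $z_i$, and the conditional mean of $\omega_w$ is $\bar\omega_{w,i}(U,v_i)$.
By Lemma~\ref{lem:deg} this mean is bounded, and it is within $\eta$ of $1$ except with probability
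$n^{-10}$.  By~\eqref{eq:z}, the first sum is at most $3k\eta I_j^t + O(n^{-10})$ in absolute value.
Our choice of $\eta$ now gives $\E Z + I_j^t \le \frac12 I_j^t + n^{-8}$.
\end{proof}

\subsection{Harmful vertices force influence}

Put $\gamma = 1/(20k)$.  We next show that vertices whose presence in a move tends to increase $f$ are
rare, even in comparison with the influence.

\begin{prop} \label{prop:harm}
  If $\rho n \le j \le 3n/4$ and $i \in \{1,2\}$, then
  \[
    \PP\bigl(\E[Z \mid S,v_i] \ge \gamma/4\bigr) \le C\bigl(\eps^2(I_j^t + I_{j-r}^t) + n^{-10}\bigr).
  \]
\end{prop}

\begin{proof}
Let $Y$ be the indicator of the event in question.  It has type $i$.  Put $\theta = \E Y$ and $I =
I_j^t + I_{j-r}^t$.  We first find a decomposition
\begin{equation} \label{eq:decomp}
  Z = L + Y_1 + \dots + Y_s, \qquad s \le k,
\end{equation}
in which $L$ is a function of $(S,v_i)$, and each $Y_l$ has a type other than $i$ and satisfies $\E
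Y_l^2 \le I$ and $\E[Y_l \mid S,v_i] = O(1/n)$.

For $i = 1$, take $L = z_1$ and let the $Y_l$ be $z_2,\dots,z_k$.  For $i = 2$, let $\bar g(S)$ be the
mean of $g(S,v)$ over $v \in W \setminus S$.  Since $k \ge 3$, we may write $Z = L + z' - R + z_3 +
\dots + z_k$ with
\[
  L = m(S+v_2) - \bar g(S), \qquad z' = m(S+v_1+v_2) - m(S+v_2), \qquad R = g(S,v_1) - \bar g(S).
\]
Both $z'$ and $R$ have type $1$.  The variable $z'$ is $z_2$ with $v_1$ and $v_2$ exchanged, so $\E
z'^2 \le I_j^t$ and $\E[z' \mid S,v_2] = 0$.  Also $\E[R \mid S,v_2] = O(1/n)$.  In the matching case
$R = 0$.  In the cycle case $R$ has the same distribution as the last increment $z_k$ of a random move
from level $j-r$, so $\E R^2 \le I_{j-r}^t$.  This establishes~\eqref{eq:decomp}.

By~\eqref{eq:decomp}, $\E[Z \mid S,v_i] = L + O(1/n)$, so $L \ge \gamma/8$ whenever $Y = 1$.  By
symmetry $\E[\omega_\sigma \mid S,v_i] = \bar\omega_{\sigma,1}(S,v_i)$, and by Lemma~\ref{lem:deg}
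this is at least $\alpha/2$ except with probability $n^{-10}$.  Thus
\[
  \E[\omega_\sigma YL] \ge \frac{\alpha\gamma}{16}(\theta - n^{-10}).
\]
Lemma~\ref{lem:mix} gives $|\E[\omega_\sigma YY_l]| \le O(\theta/n) + C_0\eps\sqrt{\theta I}$ for each
$l$.  On the other hand, $\omega_\sigma YZ \le 0$ always, by (F1).  Combining these facts, $\theta =
O(\eps\sqrt{\theta I} + n^{-10})$, which implies the proposition.
\end{proof}

\section{Perfect Matchings and Loose Hamilton Cycles} \label{sec:proof}

Let $u_1,u_2,\dots$ be a uniformly random ordering of $W$, and put
\[
  S_j = \{u_1,\dots,u_j\}, \qquad X_j = f(S_j,u_{j+1}).
\]
Then $P_j^t = \PP(X_j \ge t)$, and the passage from $X_j$ to $X_{j+r}$ is a uniformly random move.
The goal of this section is the following statement.

\begin{prop} \label{prop:zero}
  If $j$ is proper and $n/4 \le j \le 3n/4$, then $\PP(X_j = 0) \ge 3/4$.
\end{prop}

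\subsection{The starting level}

\begin{lemma} \label{lem:start}
  If $\rho n \le j \le 2\rho n$, then $\PP(X_j = \infty) \le 1/100$.
\end{lemma}

\begin{proof}
Only the cycle case needs an argument.  Split $S_j$ at random into parts $U$ and $U'$ of almost equal
size.  Apply Lemma~\ref{lem:deg} with $i = k$ to $U - x$, for each $x \in V$.  With probability at
least $1 - n^{-9}$, for every $x$ the edges through $x$ whose other vertices lie in $U$ have
$\sigma$-weight at least $\beta := (\alpha/3)(\rho/3)^{k-1}$.  Assume this holds.

Let $R_s$ consist of $a$ and all vertices joined to $a$ by a loose path in $H[U+a]$ with at most $s$
edges.  Let $s \le \log_2 n + 1$ and $x \in R_s$, and fix such a path to $x$ (the empty path if $x =
a$).  The edges through $x$ which contain another vertex of this path have weight at most
$(ks+1)\Delta_2(H)/D \le \beta/2$.  Every other edge through $x$ inside $U + x$ extends the path, and
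all its vertices lie in $R_{s+1}$.  By~\eqref{eq:mix},
\[
  \frac{\beta}{2}|R_s| \le \one_{R_s}^TA_\sigma\one_{R_{s+1}}
  \le \frac{|R_s||R_{s+1}|}{n} + \eps\sqrt{|R_s||R_{s+1}|}.
\]
Hence $|R_{s+1}| \ge \min\{2|R_s|, \beta n/4\}$, and $R = R_{\lceil \log_2 n\rceil}$ has at least
$\beta n/4$ vertices.

Let $F$ be the set of $v \in W \setminus S_j$ with $f(S_j,v) = \infty$.  No edge consists of a vertex
of $F$, a vertex of $R$, and $k-2$ vertices of $U'$.  Applying~\eqref{eq:mix} to $F,R,U',\dots,U'$
gives $|F| = O(\eps^2n)$, and the lemma follows.
\end{proof}

\subsection{Missed vertices are harmful}

When $S$ grows by one vertex at a time, $f$ oscillates for reasons of divisibility.  To separate
actual obstructions from this effect we look $2r-1$ levels ahead.  Put
\[
  \zeta_j^t = \PP\bigl(X_{j+2r-1} \ge t \mid S_j, u_{j+1}\bigr).
\]

\begin{lemma} \label{lem:holes}
  If $\rho n + 1 \le j \le n/2$ and $t \ge 1$, then
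  \[
    \PP\bigl(X_j = t \text{ and } \zeta_j^t \ge \gamma\bigr) \le \frac{Cn}{t}
    \Bigl(\eps^2\bigl(I^t_{j-1-r} + I^t_{j-1} + I^t_{j-1+r}\bigr) + n^{-10}\Bigr).
  \]
\end{lemma}

\begin{proof}
Choose a uniformly random $(j-1)$-set $B \subseteq W$ and uniformly random distinct vertices
$u,v,y_1,\dots,y_{2r-1}$ of $W \setminus B$.  Then $(B+u,v)$ is a uniform state of level $j$, and
given this state, $u$ is a uniform element of $B+u$.  Let $\mathcal{E}$ be the event that $f(B+u,v) =
t$, that $\zeta_j^t \ge \gamma$ at the state $(B+u,v)$, and that $f(B,v) < t$.  It is determined by
$(B,u,v)$.  By (F3), $\PP(\mathcal{E})$ is at least $t/n$ times the probability in the lemma.

Let $B' = B + v + y_1 + \dots + y_{r-1}$.  Consider two consecutive moves:
\begin{itemize}
  \item from $(B,v)$ to $(B',y_r)$, using the vertices $v,y_1,\dots,y_r$;
  \item from $(B',y_r)$ to $(B' + u + y_r + \dots + y_{2r-2},\ y_{2r-1})$, using the vertices
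    $y_r,u,y_{r+1},\dots,y_{2r-1}$.
\end{itemize}
Each of them, taken alone, is a uniformly random move, from level $j-1$ and $j-1+r$ respectively.  Let
$Z'$ and $Z''$ be the changes in $g$ along them.  Given $(B,u,v)$, the mean of $g$ at the final state
is exactly the value of $\zeta_j^t$ at $(B+u,v)$.  On $\mathcal{E}$ we have $g(B,v) = 0$, and so
\[
  \E[Z' \mid B,u,v] + \E[Z'' \mid B,u,v] \ge \gamma.
\]

Suppose the first term is at least $\gamma/2$.  Conditioning on $u$ changes it by only $O(1/n)$, so
$\E[Z' \mid B,v] \ge \gamma/4$.  Otherwise the second term is at least $\gamma/2$.  That term is the
mean of $\E[Z'' \mid B',u]$ over $y_1,\dots,y_{r-1}$.  Since $Z'' \le 1$, we then have $\E[Z'' \mid
B',u] \ge \gamma/4$ with conditional probability at least $\gamma/4$.  Therefore
\[
  \PP(\mathcal{E}) \le \PP\bigl(\E[Z' \mid B,v] \ge \gamma/4\bigr)
  + \frac{4}{\gamma}\,\PP\bigl(\E[Z'' \mid B',u] \ge \gamma/4\bigr).
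\]
Apply Proposition~\ref{prop:harm} to the first move with $i = 1$ and to the second with $i = 2$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Let $j_0 = \lceil \rho n\rceil$ and $T = j_0 + r \le 2\rho n$.  Summing
Proposition~\ref{prop:growth} over levels gives, for every $t$,
\begin{equation} \label{eq:budget}
  \sum_{j_0 \le l \le 3n/4} I_l^t \le 3r.
\end{equation}
The same proposition shows that $P_l^t$ increases by at most $n^{-7}$ along any progression with
difference $r$ in this range.  At the levels $j_0,\dots,j_0+r-1$, a finite deficiency is less than
$T$.  By Lemma~\ref{lem:start}, it follows that $P_l^T \le 1/50$ for all $j_0 \le l \le 3n/4$.

Let $\mathcal{J}$ be the set of proper levels between $j_0 + 2r$ and $n/4$, so $|\mathcal{J}| \ge
n/(5r)$.  Let $j \in \mathcal{J}$ and suppose that $1 \le X_j < T$.  Choose $i \in [j,j+r-1]$ for
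which $t = X_i$ is smallest.  By (F2), $1 \le t < T$.  The level $i+2r-1$ is reached from some level
in $[j,j+r-1]$ by one or two steps of size $r$.  So either $X_{i+2r-1} \ge t$, or $X_l \ge t >
X_{l+r}$ for some $l \in [j,j+2r-1]$.  Moreover,
\[
  \PP(X_i = t \text{ and } X_{i+2r-1} \ge t) \le \gamma\,\PP(X_i = t)
  + \PP(X_i = t \text{ and } \zeta_i^t \ge \gamma).
\]
Altogether,
\begin{equation} \label{eq:final}
  P_j^1 \le \frac{1}{50} + r\gamma + \sum_{l=j}^{j+2r-1}\sum_{t=1}^{T} I_l^t
  + \sum_{i=j}^{j+r-1}\sum_{t=1}^{T}\PP(X_i = t \text{ and } \zeta_i^t \ge \gamma).
\end{equation}

Average~\eqref{eq:final} over $j \in \mathcal{J}$.  We have $r\gamma \le 1/20$.  Each level $l$ occurs
at most twice, so by~\eqref{eq:budget} the first double sum averages to at most
\[
  \frac{5r}{n}\cdot 2T \cdot 3r \le 60\rho r^2 < \frac{1}{100}.
\]
By Lemma~\ref{lem:holes} and~\eqref{eq:budget}, the second averages to at most
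\[
  \frac{5r}{n}\sum_{t=1}^{T}\frac{Cn}{t}\bigl(9r\eps^2 + n^{-9}\bigr)
  = O\bigl((\eps^2 + n^{-9})\log n\bigr).
\]
Since $\eps^2\log n = c^2$, this is less than $1/100$ for small $c$.  Thus $P_j^1 \le 1/5$ for some
$j \in \mathcal{J}$.  It follows that $P_l^1 \le 1/5 + n^{-7} \le 1/4$ at every later proper level $l
\le 3n/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $k \mid n$.  Write $n = j + j'$, where $j$ and $j'$ are multiples of $k$ in $[n/4,3n/4]$, and
split $V$ at random into sets of these sizes.  By Proposition~\ref{prop:zero} in the matching case,
each set has a perfect matching with probability at least $3/4$.  So for some split both do, and $H$
has a perfect matching.

Suppose $(k-1) \mid n$.  Write $n - 2 = j + j'$, where $j,j' \in [n/4,3n/4]$ are both congruent to
$-1$ modulo $k-1$.  Choose $b \in V - a$ at random, and split $V - a - b$ at random into sets $S$ and
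$S'$ of sizes $j$ and $j'$.  Each of $(S,b)$ and $(S',b)$ is a uniform state of a proper level.  By
Proposition~\ref{prop:zero} in the cycle case, for some choice $f(S,b) = f(S',b) = 0$.  We obtain two
loose paths joining $a$ and $b$, with vertex sets $S+a+b$ and $S'+a+b$.  Their union is a loose
Hamilton cycle.
\end{proof}

\section{Random Hypergraphs} \label{sec:random}

To deduce Corollary~\ref{cor:random} we must bound $\mu$ for a random $k$-graph.  We use the method of
Kahn and Szemer\'edi~\cite{FKS}, whose deterministic part is the following lemma (see~\cite{FO}
or~\cite[Section 6]{CGJ}).

\begin{lemma} \label{lem:heavy}
  For every $C_1$ there is $C_2$ such that the following holds.  Let $B$ be a nonnegative symmetric
  $n \times n$ matrix with row sums at most $C_1d$, where $1 \le d \le n$.  Suppose that for all
  nonempty $X,Y$ with $|X| \le |Y|$, the numbers $b = \one_X^TB\one_Y$ and $b_0 = d|X||Y|/n$ satisfy
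  \[
    b \le C_1b_0 \qquad\text{or}\qquad b\log(b/b_0) \le C_1|Y|\log(en/|Y|).
  \]
  Then for all unit vectors $x$ and $y$, the sum of $|x_uy_v|B_{uv}$ over the pairs with $|x_uy_v| >
  \sqrt d/n$ is at most $C_2\sqrt d$.
\end{lemma}

\begin{prop} \label{prop:random}
  Let $H$ be the random $k$-graph with edge probability $q$, where $d = q\binom{n-1}{k-1}$ satisfies
  $\log n \le d \le \log^2 n$.  Then $\mu(H) = O_k(d^{-1/2})$ with high probability.
\end{prop}

\begin{proof}
With high probability $p = (1+O(n^{-1/3}))q$, and then $\|\E\tau - pJ\|_* = o(1)$ and $pn^{k-1} =
\Theta(d)$.  So it suffices to show that $\|\tau - \E\tau\|_* = O(\sqrt d)$.  At the cost of a factor
of $2$, we may restrict the first two arguments $x,y$ to a $1/4$-net of the unit sphere and the others
to vectors with entries $\pm1$.  This leaves $e^{O(n)}$ choices.  For each choice, call a tuple
$(v_1,\dots,v_k)$ \emph{light} if $|x_{v_1}y_{v_2}| \le \sqrt d/n$ and \emph{heavy} otherwise.

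The light tuples contribute a sum of independent centered variables, one for each $k$-set.  Each is
$O(\sqrt d/n)$ in absolute value, and the total variance is $O(qn^{k-2}) = O(d/n)$.  By Bernstein's
inequality, for large $M$ the sum exceeds $M\sqrt d$ in absolute value with probability
$e^{-\Omega(Mn)}$.  A union bound handles all choices.

The heavy tuples contribute at most $qn^{k-2}\cdot n/\sqrt d = O(\sqrt d)$ to $\E\tau$.  Their
contribution to $\tau$ is $O(\sqrt d)$ by Lemma~\ref{lem:heavy}, applied to the matrix $B$ of pair
codegrees, once we check its hypotheses.  The row sums are $O(d)$ with high probability by the
Chernoff bound.  The number $b = \one_X^TB\one_Y$ is a sum of independent variables in $[0,k^2]$ with
mean at most $2kb_0$.  So the Chernoff bound gives
\[
  \PP(b \ge s) \le \exp\Bigl(-\frac{s}{2k^2}\log\frac{s}{b_0}\Bigr)
  \qquad\text{for } s \ge (2ek)^2b_0.
\]
There are at most $(en/|Y|)^{2|Y|}$ pairs $X,Y$ of given sizes, and $|Y|\log(en/|Y|) \ge \log n$.  A
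union bound shows that the second hypothesis holds with high probability if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
By monotonicity we may assume that the expected degree is $d = C\log n$, with $C$ large.  With high
probability $D = (1+o(1))d$ and $\delta(H) \ge D/2$, by the Chernoff bound.  Also $\Delta_2(H) \le 2$
with high probability, since the expected number of pairs in three edges is $O(d^3/n)$.  By
Proposition~\ref{prop:random}, $\mu(H) = O_k(1/\sqrt{C\log n})$.  If $C$ is large enough, then
Theorem~\ref{thm:main} applies with $\alpha = 1/2$.
\end{proof}

\end{document}
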